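\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cO}{\mathcal O}\newcommand{\pt}{\mathrm{pt}}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\QS}{Q\Sigma}\DeclareMathOperator{\St}{St}\DeclareMathOperator{\re}{Re}

\title[A symplectic Kobayashi--Ochiai theorem]{A monotone $2n$-manifold with minimal
Chern number $>n$ and deformed quantum product is a homotopy $\CP^n$}
\author{Claude}
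\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a closed monotone symplectic $2n$-manifold with minimal Chern number $N>n$
either has undeformed quantum product or is homotopy equivalent to $\CP^n$. If $N=n\ge3$
and the point class has nonzero quantum square, it is simply connected of degree two and
has the $\Z[\frac12]$-cohomology ring of the quadric. With no assumption on the quantum
product, every $N$ occurs in every dimension $2n\ge4$.
\end{abstract}
\maketitle

\section{Introduction}
A basic way to study a symplectic filling is to cap it off and then recognize the closed
manifold from the rational curves it contains. In dimension four this is how McDuff
\cite{M} classified the fillings of $\RP^3$. In higher dimensions, Zhou \cite{Z1,Z2} used
curves through a point to show that $(\RP^{2n-1},\xi_{std})$ has no exact filling for
$n\ge3$, and Ghiggini and Niederkr\"uger-Eid \cite{GN} studied the same problem with lines
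in a capped filling. Such arguments lead to a question about closed manifolds: to what
extent is a symplectic manifold determined by rational curves of large Chern number?

In algebraic geometry the answer is the theorem of Kobayashi and Ochiai \cite{KO}. A Fano
$n$-fold has index at most $n+1$. The index is $n+1$ only for $\CP^n$, and it is $n$ only
for the quadric $Q^n\subset\CP^{n+1}$. The closest symplectic result in all dimensions is a
recent theorem of Zhou \cite[Theorem A]{Z3}, whose variants he applies to the uniqueness of
fillings. Suppose $[\omega]$ is integral and a class $A$ with $\omega(A)=1$ has
Gromov--Witten invariant $\la\pt,\pt\ra_A\ne0$. Then $X$ is simply connected,
$c_1=(n+1)[\omega]$, and $X$ is \emph{rationally} homotopy equivalent to $\CP^n$. To obtain
a homotopy equivalence, Zhou assumes in addition that the invariant is $\pm1$. In algebraic
geometry this number is controlled by positivity of intersections, which is unavailable for
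almost complex structures in higher dimensions. We control it by arithmetic instead, and
obtain symplectic versions of both halves of the Kobayashi--Ochiai theorem.

We call $(X,\omega)$ \emph{monotone} if $[\omega]$ is a positive multiple of $c_1$ on
$\pi_2(X)$. Its \emph{minimal Chern number} $N>0$ is defined by $c_1(\pi_2(X))=N\Z$.

\begin{theorem}\label{thm:main}
Let $X$ be a closed connected monotone symplectic manifold of dimension $2n\ge4$ with
$N\ge n+1$. If the rational quantum product differs from the cup product, then $N=n+1$ and
$X$ is homotopy equivalent to $\CP^n$. Moreover, the count of lines through two points is
$\pm1$.
\end{theorem}

In particular, the extra assumption in \cite{Z3} always holds.

\begin{corollary}\label{cor:lines}
Let $(X^{2n},\omega)$, $n\ge2$, be closed and connected with $[\omega]$ integral. If
$\omega(A)=1$ and $\la\pt,\pt\ra_A\ne0$ for some $A\in H_2(X;\Q)$, then
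$\la\pt,\pt\ra_A=\pm1$, $\int_X\omega^n=1$, and $X$ is homotopy equivalent to $\CP^n$.
\end{corollary}

The proof of Theorem \ref{thm:main} has three parts.

Steenrod part: The quantum Steenrod operations of Seidel and Wilkins \cite{SW} show that
if the product is deformed at all, then there are lines through two points. That covariant
constancy of these operations leads to the bound $N\le n+1$ is known from the study of
pseudo-rotations, see \cite{SW,Sh}.

Arithmetic part: The small quantum cohomology is now that of $\CP^n$, with the Novikov
variable multiplied by an unknown integer $\kappa$. Associativity holds for every $\kappa$.
However, the total space of the canonical bundle is Calabi--Yau, and Gopakumar--Vafa
integrality compares its invariants in different degrees. This gives
$\kappa^{p^s}\equiv\kappa^{p^{s-1}}\pmod{p^{2s}}$ for a suitable prime $p$ and all $s$,
which forces $\kappa=\pm1$.

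Topological part: The generator of $H^2$ is then invertible in quantum cohomology over every
field, and this determines the integral cohomology ring.

The same tools recognize the quadric. Here associativity allows extra cohomology in many
degrees, and we use the Steenrod operations a second time to confine it to the middle degree.

\begin{theorem}\label{thm:quadric}
Let $X$ be a closed connected monotone symplectic manifold of dimension $2n\ge6$ with
$N=n$. Suppose $\pt*\pt\ne0$ in rational quantum cohomology. Then $X$ is simply connected,
$H^2(X;\Z)=\Z h$ with $c_1=nh$ and $\int_Xh^n=2$, and there is a ring isomorphism
$H^*(X;\Z[\frac12])\cong H^*(Q^n;\Z[\frac12])$ taking $h$ to the hyperplane class.
\end{theorem}

The hypothesis says that the count of conics through three points is nonzero. It holds
whenever the even quantum cohomology is semisimple, and it excludes $\CP^{n-1}\times T^2$.
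Finally, the assumption on the quantum product in Theorem \ref{thm:main} cannot be dropped.

\begin{theorem}\label{thm:examples}
For all $n\ge2$ and $N\ge1$ there is a closed monotone symplectic $2n$-manifold with minimal
Chern number $N$.
\end{theorem}

\begin{remark}
These results fall short of the algebraic theorem in three ways. We do not determine $X$ up
to homeomorphism, a question raised in \cite{Z3}. Theorem \ref{thm:quadric} does not exclude
$2$-torsion. The manifolds in Theorem \ref{thm:examples} have infinite fundamental group,
and we do not know whether simply connected examples with $N>n+1$ exist.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}
All Gromov--Witten invariants have genus zero and are summed over the spherical classes with
a given image $A\in H_2(X;\Q)$. For monotone $X$, the primary invariants of integral classes
are integers, and the quantum product $x*y=\sum_A(x*y)_Aq^A$ is defined over every field
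\cite{MS,SW}. Here $|q^A|=2c_1(A)$. We call $c_1(A)/N$ the \emph{degree} of $A$. If $X$ is
simply connected, then $c_1=Nh$ for a primitive class $h\in H^2(X;\Z)$. We then scale
$\omega$ so that $[\omega]=h$ and put
\[ v=\int_Xh^n\in\Z_{>0}. \]
If also $b_2=1$, we write $q$ for the variable of the class of degree one.

The key statement is that the Novikov variable cannot be rescaled.

\begin{proposition}\label{prop:key}
Let $X_0$ be $\CP^n$ with $n\ge2$ or $Q^n$ with $n\ge3$, and let $h_0$ be its hyperplane
class. Let $X^{2n}$ be closed, simply connected and monotone, with $b_2=1$ and the same
minimal Chern number as $X_0$. Let $\kappa\in\Q\setminus\{0\}$. Suppose the linear map
$h_0^j\mapsto h^j$, $0\le j\le n$, intertwines the operator $h_0*$ at the parameter
$\kappa q$ with the operator $h*$ at the parameter $q$. Then $\kappa=\pm1$.
\end{proposition}

To reach this situation we need lines through two points.

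\begin{proposition}\label{prop:lines}
Under the hypotheses of Theorem \ref{thm:main}, $N=n+1$ and $\la\pt,\pt\ra_A\neq0$ for some
class $A$ of degree one.
\end{proposition}

We deduce the theorem from these two propositions before proving them. The fundamental group
is handled by a familiar degree argument, compare \cite{GN,Z3}.

\begin{lemma}\label{lem:cover}
If $X$ is closed and monotone and $\pt*\pt\ne0$, then $\pi_1(X)$ is finite and
$\pt*\pt\ne0$ on the universal cover $\widetilde X$.
\end{lemma}
\begin{proof}
Choose an integral class $x$ with $\la\pt,\pt,x\ra_A\ne0$. Consider the simple spheres in
class $A$ with three marked points, the third of which lies on a generic pseudocycle dual to
$x$. Evaluation at the first two points is a pseudocycle of nonzero degree in $X\times X$.
A sphere determines a homotopy class of paths between its two marked points. Hence the
pseudocycle lifts to the connected covering space
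$(\widetilde X\times\widetilde X)/\pi_1(X)$. By Gromov compactness the lift has relatively
compact image, so it has a degree. The degree downstairs is the sum of the local degrees on
all sheets, so the degree of the lift is nonzero and the covering space is compact. The
degree of the lift is the sum of the invariants $\la\pt,\pt,\widetilde x\ra$ of
$\widetilde X$ over the classes lying above $A$, where $\widetilde x$ is the pullback of $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:lines} and the divisor axiom, $N=n+1$ and $\pt*\pt\ne0$.

Assume first that $X$ is simply connected. Write $c_A=\la\pt,\pt\ra_A$ for $A$ of degree
one. For $\delta\in H^2(X;\Q)$ we have $\delta*\pt=\sum_A\delta(A)c_Aq^A$. The coefficient
of $q^A$ in $\delta*(h*\pt)=h*(\delta*\pt)$ gives $c_A\delta=c_A\delta(A)h$. Since some
$c_A$ is nonzero, $b_2=1$. Let $c\ne0$ be the count of lines through two points. For degree
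reasons, over any field $\F$,
\begin{equation}\label{eq:P}
h*x=h\cup x\quad\text{for }|x|<2n,\qquad h*\pt=cq .
\end{equation}
In particular $h*h^n=vcq$, so Proposition \ref{prop:key} applies with $X_0=\CP^n$ and
$\kappa=vc$. As $v$ and $c$ are integers and $v>0$, we get $v=1$ and $c=\pm1$.

Set $q=1$. Then $h$ is invertible in quantum cohomology over $\F$. By \eqref{eq:P}, the map
$h\cup:H^j(X;\F)\to H^{j+2}(X;\F)$ is injective for $j<2n$. So odd cohomology vanishes and
every even group injects into $H^{2n}(X;\F)$. Thus $H^*(X;\F)=\F[h]/(h^{n+1})$ for every
$\F$, and hence $H^*(X;\Z)=\Z[h]/(h^{n+1})$. The map $X\to\CP^\infty$ classifying $h$
deforms into $\CP^n$. The resulting map is a homotopy equivalence by Whitehead's theorem.

In general, Lemma \ref{lem:cover} shows that $\widetilde X$ is closed and satisfies the
hypotheses, so it is a homotopy $\CP^n$. A deck transformation preserves $h$, so it has
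Lefschetz number $n+1$ and a fixed point. Therefore $X=\widetilde X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lines}]
By \cite[Theorem A]{Z3}, $c_1=(n+1)[\omega]$ in rational cohomology. So $X$ is monotone with
$N\ge n+1$, and its product is deformed. Theorem \ref{thm:main} applies. It gives $N=n+1$,
so $[\omega]=h$, and its proof gives $v=1$.
\end{proof}

It remains to prove the two propositions.

\subsection{Setup of quantum Steenrod operations}
Call a prime $p$ \emph{large} if $p>2n+N$ and $H^*(X;\Z)$ has no $p$-torsion. For such $p$,
the quantum product over $\F_p$ is the reduction of the integral one. Let $t$ and $\theta$
be the generators of $H^*(B\Z/p;\F_p)$, of degrees $2$ and $1$. Let $\Lambda$ be the Novikov
ring over $\F_p$ spanned by $1$ and the $q^A$ of positive degree. On
$H^*(X;\Lambda)[[t,\theta]]$ consider the quantum connection
\[ \nabla=t\partial+c_1*\,,\qquad \partial q^A=c_1(A)q^A. \]
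For each homogeneous $b\in H^*(X;\F_p)$, Seidel and Wilkins \cite{SW} construct a
$\Lambda[[t,\theta]]$-linear endomorphism $\QS_b$ of degree $p|b|$ with the following
properties.
\begin{enumerate}
\item[(S1)] $\QS_b$ commutes with $\nabla$.
\item[(S2)] The $q^0$-term of $\QS_b$ is cup product with the total Steenrod power $\St(b)$.
\item[(S3)] At $t=\theta=0$, $\QS_b$ is quantum multiplication by $b^{*p}$.
\item[(S4)] $\QS_b\circ\QS_{b'}=\pm\sum_Aq^{pA}\,\QS_{(b*b')_A}$.
\end{enumerate}
For large $p$, the Bockstein and the reduced powers of positive degree vanish on $X$. Hence
\begin{equation}\label{eq:St}
\St(b)=\epsilon\,t^{(p-1)|b|/2}\,b,
\end{equation}
where $\epsilon\in\F_p^\times$ depends only on $p$ and $|b|$.

\begin{lemma}\label{lem:flat}
Let $p$ be large. Let $R=\sum R_Aq^A$ be a section annihilated by $\nabla$, or an
endomorphism commuting with $\nabla$. If $R_0=0$, then $R_A=0$ for all $A$ of degree less
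than $p$.
\end{lemma}
\begin{proof}
Suppose $R_A\ne0$ with $A$ of least degree $d$, and $d<p$. The coefficient of $q^A$ in the
equation for $R$ reads $(Ndt+c_1\cup)R_A=0$, or $NdtR_A+[c_1\cup,R_A]=0$, respectively. The
operators $c_1\cup$ and $[c_1\cup,\cdot\,]$ are nilpotent, and $Nd\ne0$ in $\F_p$. So
$R_A=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lines}]
A nonzero invariant $\la x,y\ra_A$ with $A\ne0$ satisfies
$|x|+|y|=2n-2+2c_1(A)\ge4n$. This forces $c_1(A)=N=n+1$ and $|x|=|y|=2n$. So if the
proposition fails, the divisor axiom gives $c_1*=c_1\cup$.

Let $p$ be large. Then $R=\QS_b-\St(b)\cup$ commutes with $\nabla$ and has $R_0=0$. By Lemma
\ref{lem:flat}, every term of $R(x)$ has degree at least $2Np$. On the other hand, $R(x)$
has degree $p|b|+|x|\le2np+2n<2Np$. Thus $\QS_b=\St(b)\cup$ for all $b$. Applying (S4) to
$1$ gives
\[ \St(b)\St(b')=\pm\sum_Aq^{pA}\St\big((b*b')_A\big). \]
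By \eqref{eq:St}, $(b*b')_A=0$ over $\F_p$ for every $A\ne0$. As this holds for all large
$p$, the rational quantum product is the cup product, contrary to the hypothesis.
\end{proof}

\subsection{Integrality on the canonical bundle}
Let $X$ be as in Proposition \ref{prop:key}, and let $L$ be the line bundle with $c_1(L)=h$.
On the moduli space $\overline{\mathcal M}_{0,1}(X,d)$ of stable maps $u$ of degree $d>0$,
the spaces $H^1(u^*L^{-N})$ form a bundle $V_d$ of rank $Nd-1$. Define
\[ K_d(X)=\int_{[\overline{\mathcal M}_{0,1}(X,d)]^{vir}}e(V_d)\cup ev^*h^{n-1}\in\Q. \]
We use two known theorems about these numbers.

The first is genus zero Gopakumar--Vafa integrality, conjectured in this form by Klemm and
Pandharipande \cite{KP} and proved by Ionel and Parker \cite[\S9]{IP}. On a semipositive
symplectic manifold of dimension at least six, let $A\ne0$ satisfy $c_1(A)=0$ and let
$\gamma$ be an integral class. Then
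\[ \la\gamma\ra_A=\sum_{A=mB}m^{-2}\,n_B(\gamma)\qquad\text{with }n_B(\gamma)\in\Z. \]
We apply this to the total space $Y$ of $L^{-N}$. It has $c_1(Y)=0$ and dimension
$2n+2\ge6$. A compatible almost complex structure on $X$ and a connection with curvature
proportional to $\omega$ give an almost complex structure on $Y$ for which the squared fibre
norm is plurisubharmonic. Its spheres lie in the zero section, and their normal obstruction
bundle is $V_d$. So $K_d(X)$ is the invariant $\la h^{n-1}\ra_d$ of $Y$. The theorem in
\cite{IP} is stated for closed manifolds, where closedness serves to give Gromov
compactness. On $Y$ we keep the almost complex structure fixed outside a disc bundle, and
the maximum principle confines all closed curves to that disc bundle, so the same proof
applies. Multiplying the formula by $d^2$, we obtain integers $n_e$ with
\begin{equation}\label{eq:GV}
d^2K_d(X)=\sum_{e\mid d}e^2n_e .
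\end{equation}

The second is the mirror formula for a concave line bundle. It is due to Givental \cite{Gi}
and follows for a general target from the quantum Riemann--Roch theorem of Coates and
Givental \cite{CG}; see \cite{Co} for almost K\"ahler targets. Write the small $J$-function
of $X$ as $q^{h/z}\sum_dq^dJ_d$, where $J_0=1$ and $J_d=ev_*\frac1{z(z-\psi)}$. Put
\[ I_X(q)=\sum_{d\ge0}q^dJ_d\prod_{k=0}^{Nd-1}(-Nh-kz)=1+f(q)\frac hz+O(z^{-2}). \]
Then, with $Q=qe^{f(q)}$,
\[ e^{-f(q)h/z}I_X(q)=1-Nh\sum_{d>0}Q^d\,ev_*\frac{e(V_d)}{z(z-\psi)}. \]
The class $ev_*e(V_d)$ lies in $H^2(X;\Q)$, so it equals $K_d(X)h/v$. Therefore
\begin{equation}\label{eq:mirror}
e^{-f(q)h/z}I_X(q)=1-\frac{Nh^2}{z^2}\sum_{d>0}\frac{K_d(X)}v\,Q^d+O(z^{-3}).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $v_0=\int_{X_0}h_0^n$ and $y_d=d^2K_d(X_0)$. By \eqref{eq:GV} for $X_0$, each $y_d$ is
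an integer.

\textbf{Step 1:} $K_d(X)=\frac v{v_0}\kappa^dK_d(X_0)$.

Since $2N>n+1$, we can write $h*=h\cup+\,qT$. The quantum differential equation says that
$J_d=M_d(1)$, where $M_0=\mathrm{id}$ and
\[ dz\,M_d+[h\cup,M_d]=M_{d-1}T . \]
The commutator with $h\cup$ is nilpotent. So $M_d$ is a universal noncommutative polynomial
in $h\cup$ and $T$ over $\Q[z^{-1}]$, homogeneous of degree $d$ in $T$. Both operators
preserve the span of the $h^j$, and on this span $T$ is $\kappa$ times the corresponding
operator of $X_0$. Identifying $h$ with $h_0$, we get $J_d(X)=\kappa^dJ_d(X_0)$, and hence
$I_X(q)=I_{X_0}(\kappa q)$. Since $h^2\ne0$, the claim follows by comparing
\eqref{eq:mirror} for $X$ and for $X_0$.

\textbf{Step 2:} $y_1\ne0$.

Let $S$ be the tautological rank two bundle on the variety of lines in $X_0$. By Serre
duality, $V_1^*$ is the pullback of $\mathrm{Sym}^{N-2}S^*\otimes\det S^*$, which is ample
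of rank $N-1$. Up to sign, $y_1$ is the top Chern class of this bundle evaluated on the
nonzero effective cycle of lines meeting a general linear curve section of $X_0$. That
number is positive by Bloch--Gieseker \cite{BG}.

\textbf{Step 3:} $\kappa=\pm1$.

Choose an odd prime $p$ for which $\kappa$, $v$, $v_0$ and $y_1$ are $p$-adic units.
Applying \eqref{eq:GV} to $X_0$ gives, for all $s\ge1$,
\[ y_{p^s}\equiv y_{p^{s-1}}\pmod{p^{2s}}. \]
In particular every $y_{p^s}$ is a $p$-adic unit. Applying \eqref{eq:GV} to $X$ and using
Step 1 gives
\[ \kappa^{p^s}y_{p^s}\equiv\kappa^{p^{s-1}}y_{p^{s-1}}\pmod{p^{2s}}. \]
Together these say that $w=\kappa^{p-1}$ satisfies $w^{p^{s-1}}\equiv1\pmod{p^{2s}}$ for all
$s$. Suppose $w\ne1$, and let $m\ge1$ be the $p$-adic valuation of $w-1$. Since $p$ is odd,
$w^{p^{s-1}}-1$ has valuation exactly $m+s-1$. This is less than $2s$ when $s\ge m$, a
contradiction. Hence $\kappa^{p-1}=1$, and the rational number $\kappa$ is $\pm1$.
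\end{proof}

\section{Generalizations}
We now prove Theorems \ref{thm:quadric} and \ref{thm:examples}. In the next three
propositions, $X$ satisfies the hypotheses of Theorem \ref{thm:quadric} and is simply
connected. Since $h$ is primitive, there is $\ell\in H^{2n-2}(X;\Z)$ with $h\cup\ell=\pt$.
We write $(x,y)=\int_Xx\cup y$.

\begin{proposition}\label{prop:degree}
We have $b_2=1$ and $v=2$. There is $c\in\{1,-1\}$ such that, over any field,
\begin{equation}\label{eq:Q}
h*x=\begin{cases}h\cup x,&|x|<2n-2,\\ (h,x)(\pt+cq),&|x|=2n-2,\end{cases}
\qquad h*\pt=cq\,h .
\end{equation}
\end{proposition}
\begin{proof}
\textbf{Step 1:} $b_2=1$.

For $A$ of degree one, define $D_A\in H^2(X;\Q)$ by $(D_A,x)=\la\pt,x\ra_A$. Let
$\delta\in H^2(X;\Q)$. For degree reasons $\delta*=\delta\cup$ in degrees below $2n-2$. Also
$H^{2n-1}=0$, and for $|x|=2n-2$,
\[ \delta*x=(\delta,x)\pt+\sum_A\delta(A)(D_A,x)q^A,\qquad
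   \delta*\pt=\sum_A\delta(A)D_Aq^A . \]
If all $D_A$ vanish, then $h*=h\cup$ and $v^2\,\pt*\pt=h^{*2n}=0$. So some $D_A\ne0$.

Suppose $b_2\ge2$. Fix $A$ with $D_A\ne0$, and let $\delta\ne0$ satisfy $\delta(A)=0$. The
coefficients of $q^A$ in $\delta*(h*x)=h*(\delta*x)$ and in
$\delta*(h*\pt)=h*(\delta*\pt)$ give
\[ (D_A,x)\,\delta=(\delta,x)\,D_A,\qquad \delta\cup D_A=0 . \]
Hence $D_A$ spans the annihilator of $A$. It follows that $b_2=2$, $D_A(A)=0$ and
$D_A^2=0$. If $D_{A'}\ne0$ for a second class $A'$ of degree one, then $D_A$ and $D_{A'}$
span $H^2$. Both have square zero, so $h^3=0$, which is impossible for $n\ge3$. Thus $A$ is
unique, and $D_A(A)=0$ gives $D_A*=D_A\cup$. Choose $x$ with $D_A\cup x=\pt$. Then
$\pt*\pt=D_A*D_A*x*x=0$, a contradiction.

\textbf{Step 2:} $v=2$ and $c=\pm1$.

By Step 1, $D_A=ch$, where $c=\la\pt,\ell\ra_A$ is a nonzero integer. This gives
\eqref{eq:Q} over $\Q$. It also gives \eqref{eq:Q} over any field $\F$, because $H_1(X)=0$
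implies $H^{2n-2}(X;\F)=H^{2n-2}(X;\Z)\otimes\F$. In particular,
\[ h*h^{n-1}=h^n+vcq,\qquad h*h^n=vcq\,h. \]
For $Q^n$ the same formulas hold with $vc=2$. So Proposition \ref{prop:key} applies with
$\kappa=vc/2$, and $vc=\pm2$. The Wu formula $Sq^2(h^{n-1})=w_2\cup h^{n-1}$ reads
$(n-1)v\equiv nv\pmod 2$. Thus $v$ is even, so $v=2$ and $c=\pm1$.
\end{proof}

For a field $\F$ and $0<j<2n$, let $P^j(\F)$ be the kernel of
$h\cup:H^j(X;\F)\to H^{j+2}(X;\F)$. Put $\zeta=\pt-cq$.

\begin{proposition}\label{prop:units}
Let $\operatorname{char}\F\ne2$ and set $q=1$. The ideal $\mathcal I=\ker(h*)$ equals
$\F\zeta\oplus\bigoplus_jP^j(\F)$, and it is a ring with unit $-\zeta/2c$. For every nonzero
$a\in P^j(\F)$ there is $b\in P^{2n-j}(\F)$ with $a\cup b=\pt$ and $a*b=\zeta$. Consequently
$\dim P^j(\F)\le1$ and $H^{\mathrm{odd}}(X;\F)=0$.
\end{proposition}
\begin{proof}
The quantum cohomology is graded by $\Z/2n$, and the description of $\mathcal I$ follows
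from \eqref{eq:Q}. If $x\in\mathcal I$, then $(\pt+c)*x=\ell*h*x=0$, so $\zeta*x=-2cx$.
Thus $e=-\zeta/2c$ is the unit of $\mathcal I$.

Given $a$, choose $b'$ with $a\cup b'=\pt$. The product $a*b'$ lies in the degree zero part
$\F\zeta$ of $\mathcal I$, and its $\pt$-coefficient is $1$. So $a*b'=\zeta$. Then $b=e*b'$
lies in $P^{2n-j}(\F)$ and satisfies $a*b=\zeta$, hence also $a\cup b=\pt$.

It follows that $a$ and $b$ are invertible in $\mathcal I$. Multiplication by $b$ embeds
$P^j(\F)$ in $\F\zeta$. Moreover $a*a\ne0$, so $j$ is even. A nonzero class of the highest
odd degree would lie in some $P^j(\F)$, so there is no odd cohomology.
\end{proof}

\begin{proposition}\label{prop:middle}
We have $P^j(\Q)=0$ for $j\ne n$. If $a\in P^n(\Q)$ is nonzero and $u=(a,a)$, then for all
but finitely many primes $p$ the Legendre symbol $\left(\frac up\right)$ depends only on $n$
and $p$.
\end{proposition}
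\begin{proof}
Let $a\in P^j(\Q)$ be nonzero, and take $b\in P^{2n-j}(\Q)$ with $a\cup b=\pt$. Let $p$ be a
large prime at which $a$ and $b$ are integral, and reduce them modulo $p$. We restore the
variable $q$.

The operator $ndt+c_1\cup$ is invertible over $\F_p[t^{\pm1}]$ for $0<d<p$. So there is a
unique series
\[ \sigma=\pt+\sum_{0<d<p}\sigma_dq^d,\qquad \sigma_d\in H^*(X;\F_p)[t^{\pm1}], \]
with $\nabla\sigma\equiv0\pmod{q^p}$. It does not depend on $a$ or $b$.

Since $h*a=0$, we have $\nabla a=0$. By (S1), $\nabla\QS_b(a)=0$. By (S2) and \eqref{eq:St},
the $q^0$-term of $\QS_b(a)$ is $\epsilon t^{(p-1)|b|/2}\pt$. The degree of $\QS_b(a)$ is
$(p-1)|b|+2n<2np$, so it contains no $q^d$ with $d\ge p$. By uniqueness,
\begin{equation}\label{eq:sigma}
\QS_b(a)=\epsilon\,t^{(p-1)|b|/2}\,\sigma .
\end{equation}
The left side has no negative powers of $t$. By (S3), its value at $t=0$ is $b^{*p}*a$,
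which is nonzero by Proposition \ref{prop:units} over $\F_p$. Hence $\sigma$ has a pole of
order exactly $(p-1)|b|/2$ at $t=0$. Exchanging $a$ and $b$ shows that this order is also
$(p-1)|a|/2$. Therefore $|a|=|b|=n$.

Now let $|a|=n$. Then $b=a/u$ and $a*a=u\zeta$. The argument for \eqref{eq:sigma} gives
$\QS_a(a)=\epsilon u\,t^{(p-1)n/2}\sigma$. Set $t=0$ and use $\zeta*\zeta=-2cq\,\zeta$. After
dividing by $u$, we get
\[ u^{(p-1)/2}(-2cq)^{(p-1)/2}\,\zeta=\epsilon\,\big(t^{(p-1)n/2}\sigma\big)\big|_{t=0}. \]
By Proposition \ref{prop:degree}, $\zeta$ and $\sigma$ lie in the span of the $h^j$. Their
coefficients, as functions of $t$ and $cq$, depend only on $n$ and $p$. So the same is true
of $u^{(p-1)/2}\in\F_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quadric}]
Assume first that $X$ is simply connected. The statements about $H^2$ are in Proposition
\ref{prop:degree}. Integral $p$-torsion would produce classes over $\F_p$ in two consecutive
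degrees. So by Proposition \ref{prop:units}, $H^*(X;\Z[\frac12])$ is free and concentrated
in even degrees.

By Proposition \ref{prop:middle}, $h\cup$ is rationally injective in all degrees $j<2n$ other
than $n$. With Poincar\'e duality this gives $H^{2j}(X;\Q)=\Q h^j$ for $2j\ne n$. Since
$(h^j,h^{n-j})=2$ is a unit in $\Z[\frac12]$, the class $h^j$ generates over $\Z[\frac12]$.
For odd $n$ the ring is therefore $\Z[\frac12][h]/(h^{n+1})$, as it is for $Q^n$.

Let $n$ be even. Then $H^n(X;\Q)=\Q h^{n/2}\oplus P^n(\Q)$ has rank at most two. The
unimodular lattice $H^n(X;\Z)/\mathrm{torsion}$ contains the vector $h^{n/2}$ of square $2$.
So the lattice has rank two, and the orthogonal complement of $h^{n/2}$ is generated by a
class $a$ with $u=(a,a)=\pm2$. This class spans $P^n(\Q)$. Together with the $h^j$ it forms
a basis over $\Z[\frac12]$, and the ring is determined by $h\cup a=0$ and
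$a\cup a=\frac u2h^n$. The quadric itself satisfies our hypotheses. Applying Proposition
\ref{prop:middle} to $X$ and to $Q^n$ with a large prime $p\equiv3\pmod4$ shows that $u$ has
the same sign for both. So the two rings are isomorphic.

In general, $\widetilde X$ is closed and satisfies the hypotheses by Lemma \ref{lem:cover}.
A deck transformation fixes every $h^j$ and acts by $\pm1$ on $P^n(\Q)$. Its Lefschetz number
is at least $n$, so it has a fixed point. Therefore $X=\widetilde X$.
\end{proof}

For the last theorem we start from a K\"ahler surface whose negative spheres account for all
of $c_1$ on $\pi_2$, and we deform their area through zero. Branched covers were used to
control $\omega$ and $c_1$ on $\pi_2$ by Gompf \cite{Go}. Changing the sign of the area of a
negative surface goes back to Li and Usher \cite{LU}.

\begin{proof}[Proof of Theorem \ref{thm:examples}]
It is enough to treat $n=2$, since we can multiply by $T^{2n-4}$. Put $k=N+2$. Let $C\to E$
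be the cyclic $k$-fold cover of an elliptic curve obtained by taking the $k$th root of a
section with $k$ simple zeros. The quotient $S=(C\times C)/\Z_k$ by the diagonal action has
$k^2$ singular points, each modelled on $\mathbb C^2/\Z_k$ with the scalar action. Let $M$
be its minimal resolution. The exceptional curve $\Sigma$ is a disjoint union of spheres
$\Sigma_i$, and near each of them $M$ is a neighbourhood of the zero section in $\cO(-k)$.

The blow-up of $C\times C$ at the fixed points is a cyclic cover of $M$ branched along
$\Sigma$, with the same normal rotation along every component. So $[\Sigma]=k\lambda$ for
some $\lambda\in H^2(M;\Z)$, and $\lambda(\Sigma_i)=-1$. The canonical class of $S$ is
rationally pulled back from $E\times E$, and each $\Sigma_i$ has discrepancy $-(k-2)/k$.
Classes pulled back from $E\times E$ vanish on spheres, so
\begin{equation}\label{eq:c1}
c_1(M)=N\lambda\quad\text{on }\pi_2(M),\qquad \lambda(\pi_2(M))=\Z .
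\end{equation}

The map $S\to E\times E$ is finite. So $S$ embeds in projective space by a line bundle
pulled back from $E\times E$. Let $\omega_0$ be the pullback to $M$ of the Fubini--Study
form. It is semipositive, it is positive away from $\Sigma$, and it vanishes on $\pi_2(M)$.

The canonical bundle of $\cO(-k)$ is the pullback of $\cO(k-2)$. Hence near $\Sigma$ there
is a holomorphic $2$-form $\eta$ that vanishes at only a finite set $Z$ of points of
$\Sigma$. It is closed and pulls back to zero on $\Sigma$, so $\re\eta=d\beta$ near $\Sigma$.
Extend $\beta$ to $M$, leaving it unchanged on a closed neighbourhood $U$ of $\Sigma$. Let
$\varphi$ be a smooth function on $M$ that is strictly plurisubharmonic on an open
neighbourhood $V\subset U$ of $Z$, and let $\Omega$ be a K\"ahler form on $M$. For $s\ge0$
put
\[ \alpha_s=\omega_0+\delta\,dd^c\varphi+s\Omega,\qquad
   \Omega_s=\alpha_s+\varepsilon\,d\beta . \]
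We claim that all $\Omega_s$ are symplectic if we choose first $\varepsilon>0$ and then
$\delta>0$ small. Outside $U$ they tame the complex structure. On $U$, consideration of type
gives $\Omega_s^2=\alpha_s^2+\varepsilon^2(\re\eta)^2$. This is positive on $V$, where
$\alpha_s>0$. On the compact set $U\setminus V$, the form
$\omega_0^2+\varepsilon^2(\re\eta)^2$ is positive. Hence $\Omega_s^2>0$ there for
$0\le s\le1$ and small $\delta$, while $\alpha_s>0$ for $s\ge1$. This proves the claim.

For large $s$ the form $\Omega_s$ tames the complex structure. So $\Omega_0$ has first Chern
class $c_1(M)$, and $[\Omega_0]=[\omega_0]$ vanishes on $\pi_2(M)$. Add to $\Omega_0$ a small
positive multiple of a closed form representing $\lambda$. By \eqref{eq:c1}, the resulting
symplectic form is monotone with minimal Chern number $N$.
\end{proof}

Our congruences use only odd primes, so they see neither the sign of $c$ nor the $2$-torsion
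in Theorem \ref{thm:quadric}. We expect both to be standard.

\begin{conjecture}
In Theorems \ref{thm:main} and \ref{thm:quadric} the count of lines $c$ equals $1$, and in
Theorem \ref{thm:quadric} the manifold $X$ has the integral cohomology ring of $Q^n$.
\end{conjecture}

\end{document}
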